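\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\T}{\mathsf T}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Capa}{Cap}
\newcommand{\introheading}[1]{\par\medskip\noindent\textbf{#1.}\par\smallskip}

\title[Locality of non-Hermitian spectra]
{Locality of the spectrum for non-Hermitian random matrices: bounded degree, arbitrary geometry and Dyson's bound}
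\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study non-Hermitian random matrices whose rows may contain only boundedly
many random entries, placed in an arbitrary pattern. We prove that their
eigenvalue distribution is a local quantity. Take any Benjamini--Schramm
convergent sequence of undirected or vertex-transitive graphs of bounded
degree, and give the directed edges iid weights with finite variance and a
H\"older-continuous law. Then the empirical spectral distribution converges to
the Brown measure of the limiting operator. No amenability, expansion or
randomness of the graph is needed.

The result follows from a nonasymptotic estimate. For a random matrix with
independent anti-concentrated rows, whose law is invariant under transposition
or under a transitive permutation group, the expected fraction of singular
values below $\eta$ is $O(\log\log(1/\eta)/\log^2(1/\eta))$. The constant does
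not depend on the dimension or on the variance profile, and Dyson's chain shows
that the rate is optimal up to the factor $\log\log$. Without any symmetry, the
estimate holds after a deterministic diagonal similarity. This gives a convex
variational formula for the logarithmic potential. The proof compares all
minors with principal minors through a capacity inequality for stable
polynomials, and then applies linear programming duality.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For an $N\times N$ matrix $X$, write
\[
 \mu_X:=\frac1N\sum_{j=1}^N\delta_{\lambda_j(X)},\qquad
 \nu_X:=\frac1N\sum_{j=1}^N\delta_{s_j(X)}
\]
for its empirical spectral distribution (ESD) and for the distribution of its
singular values $s_1\ge\dots\ge s_N$. When $X$ has iid centered entries of
variance $1/N$, the ESD converges to the circular law
\cite{Girko,Bai,TaoVu}; see \cite{BC} for a survey. The same limit persists
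in sparse iid matrices \cite{RT} and in periodic band matrices \cite{HanBand},
provided that the number of entries per row tends to infinity.

When that number stays bounded, the limit must depend on the entry law and on
the geometry. In the Hermitian case the answer is classical. The moments of
the ESD count closed walks, so the ESD is continuous under local
(Benjamini--Schramm) convergence of the underlying graph \cite{BS,AL}. In the
non-Hermitian case the local limit still supplies a natural candidate, the
Brown measure of the limiting operator \cite{Brown,HaSch}. It is the measure
computed by the cavity method \cite{RP}. Local convergence alone does not show
that the eigenvalues approach it. Even the existence of a limit for general
band matrices of fixed width is recorded as open in
\cite[Section~1]{HanBand}.

\introheading{The hard-edge obstruction}
The logarithmic potential of $\mu_X$ is
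\[
 \frac1N\log|\det(X-z)|=\int\log s\,d\nu_{X-z}(s).
\]
Local convergence identifies the weak limit of $\nu_{X-z}$. To pass to the
limit in the logarithm, one needs a bound on $\nu_{X-z}([0,\eta])$ that is
uniform in $N$ and integrable against $d\eta/\eta$. A lower bound $e^{-CN}$ on
the determinant gives $C/\log(1/\eta)$, as in \cite{CS,Luck94}, and this just
fails to be integrable. Any higher power of the logarithm would suffice. The
same gap occurs in L\"uck's determinant approximation problem \cite{Luck16}.

Two examples limit what can be true. First, a weighted directed cycle and a
weighted directed path have the same local limit, yet the path gives a
nilpotent matrix. This is the simplest instance of the non-Hermitian skin
effect, and it shows that some hypothesis on the geometry is necessary.
Second, on the cycle itself $\nu_{X-z}([0,\eta])$ can be as large as
$1/\log^2(1/\eta)$. This is Dyson's singularity \cite{Dyson,KV}. It rules out
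a general polynomial bound.

\introheading{Previous results for sparse and banded matrices}
At growing degree the global theory is well advanced. Han \cite{HanBand}
proved the circular law for several periodic band models with continuous
entries at every diverging bandwidth. Han and Song \cite{HanSong} then treated
all doubly stochastic variance profiles with vanishing largest entry, by a
second-moment method.

At bounded degree, the results known to us rely on a special geometry. In one
dimension, Goldsheid and Khoruzhenko \cite{GK} treated Jacobi matrices by
transfer matrices. Han \cite{HanPoisson} constructed the infinite-volume
eigenvalue density of the Gaussian three-block ring at every width, as part of
a study of its local statistics. For random graphs, the limit is known for
directed Erd\H os--R\'enyi graphs \cite{SSS} and for random regular digraphs
\cite{HeHuang}; there the randomness of the graph is essential. For a general
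matrix, \'Sniady \cite{Sniady} obtained convergence to the Brown measure after
adding a small Gaussian perturbation to all $N^2$ entries; see also \cite{GWZ}.

\introheading{Main results}
We show that the two examples above are essentially the worst cases.
\begin{enumerate}[leftmargin=2em]
\item Theorem~\ref{thm:graphs} proves convergence to the Brown measure for
 random weights on every locally convergent sequence of undirected or
 vertex-transitive graphs of bounded degree.
\item Theorem~\ref{thm:dyson} proves Dyson's rate, up to a factor
 $\log\log(1/\eta)$, as a universal upper bound on the fraction of small
 singular values. It also gives $s_N\ge\exp(-C\sqrt{N\log N})$ with high
 probability, whatever the variance profile.
\item Theorems~\ref{thm:variational} and~\ref{thm:esd} remove every symmetry
 assumption. The logarithmic potential is the regularized potential minimized
 over diagonal similarities. In this precise sense the skin effect is the only
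 obstruction to locality.
\item Theorem~\ref{thm:diagonal} shows that, for complex symmetric or
 transitive matrices, \'Sniady's theorem holds with a diagonal perturbation.
\end{enumerate}

\introheading{Idea of the proof}
The regularized determinant $\det(MM^*+\eta^2)$ is a sum of squared minors of
$M$, with weight $\eta^{2k}$ when $k$ rows and $k$ columns are deleted. We must
compare these minors with $\det M$. Principal minors are easy to compare,
since they can be peeled off one row at a time. No such bound can hold for an
individual nonprincipal minor, because a diagonal similarity rescales it
without changing $\det M$.

We therefore consider families of minors in which each index is deleted as a
row exactly as often as it is deleted as a column. The geometric mean of such
a family is invariant under diagonal similarities, and a capacity inequality
bounds it by principal minors. Linear programming duality turns these bounds
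into one deterministic similarity, after which every minor is controlled in
logarithmic mean. Under either symmetry, the similarity can be taken trivial.

Finally, the logarithm of each minor has subgaussian fluctuations of size
$\sqrt N$. There are $\exp(O(k\log(eN/k)))$ minors of corank $k$. Hence $k$
singular values of size $e^{-\lambda}$ can occur only if
$k\lambda\lesssim\sqrt{Nk\log(eN/k)}$. This is Dyson's rate, up to the stated
factor.

\introheading{Related methods}
The capacity method is due to Gurvits \cite{Gurvits}. The deterministic
inequality that we use is a special case of one proved by Anari and Oveis
Gharan \cite{AO}, and is closely related to \cite{SV}; we include a proof. The
row estimates follow the fractional moment method \cite{AM}, Barvinok's
analysis of determinant estimators \cite{Barvinok}, and the scale-free bounds
for affine logarithms in \cite{HanBand}. Diagonal similarities are the
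imaginary gauge transformations of Hatano and Nelson \cite{HN}. A minimization
over linear gauges was proposed for nonrandom lattice operators in \cite{WSW}.
Our results also parallel the theory of perfect matchings, whose entropy is
local on vertex-transitive bipartite graphs \cite{Csikvari} but not on general
regular ones \cite{ACFK}.

\introheading{Organization}
Section~\ref{sec:results} states the results, and Section~\ref{sec:rows}
collects the probabilistic inputs. Part~1 proves the hard-edge estimates.
Part~2 deduces the limit theorems. Appendix~\ref{app:entries} verifies the row
hypothesis for independent entries, and Appendix~\ref{app:dyson} proves the
lower bound for Dyson's chain.

\section{Models and main results}\label{sec:results}

For $\eta\ge0$ and $h\in\R^N$, set
\[
 L_\eta(M):=\frac1{2N}\log\det(MM^*+\eta^2),\qquad
 (M^h)_{ij}:=e^{h_i-h_j}M_{ij}.
\]
Thus $L_0(M)=N^{-1}\log|\det M|=L_0(M^h)$. We call a real or complex random
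variable $\xi$ \emph{regular} if it has finite variance and, for some
$\alpha_0\in(0,1]$ and $K_0<\infty$,
\begin{equation}\label{eq:regular}
 \sup_{w\in\C}\Pp\{|\xi-w|\le r\}\le K_0r^{\alpha_0}\qquad(r>0).
\end{equation}
Every finite-variance law with a bounded density on $\R$ or $\C$ is regular.
So is the uniform law on the unit circle.

\subsection{Weighted graphs}
Let $G_N$ be a directed graph on $N$ vertices, without loops or multiple edges.
We call it undirected if every edge occurs in both directions. Define
\begin{equation}\label{eq:graph}
 (X_N)_{ij}:=w_{ij}\mathbf 1_{\{i\to j\}}+v_i\mathbf 1_{\{i=j\}}.
\end{equation}
The weights $w_{ij}$ are either iid regular variables or all equal to $1$. The
potentials $v_i$ are either iid regular variables or all equal to $0$. The two
families are independent, their laws do not depend on $N$, and at least one of
them is random.

The graphs \emph{converge locally} to a random rooted graph $(G,o)$ if, for
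every $R$, the ball of radius $R$ around a uniform vertex converges in law to
the ball around $o$. Formula \eqref{eq:graph} then defines an operator
$X_\infty$ on $\ell^2(G)$. It is a square-integrable element of the von Neumann
algebra with trace $\tau(T)=\E\langle\delta_o,T\delta_o\rangle$; see
\cite[Section~5]{AL}. Its \emph{Brown measure} \cite{Brown,HaSch} is
\[
 \mu_\infty:=\frac1{2\pi}\Delta U,\qquad U(z):=\tau(\log|X_\infty-z|).
\]

\begin{theorem}[Locality of the spectrum]\label{thm:graphs}
Suppose that the graphs $G_N$ have uniformly bounded degrees and converge
locally, and that each is undirected or vertex-transitive. Then
\[
 \mu_{X_N}\Longrightarrow\mu_\infty\qquad\text{in probability}.
\]
Moreover, for every $z\ne0$, $U(z)$ is finite and $L_0(X_N-z)\to U(z)$ in
probability. If the graphs are undirected and $\E w_{ij}=0$, the degree bound
can be replaced by uniform integrability of the degree of a uniform vertex.
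\end{theorem}

\begin{remark}[Examples]
The theorem covers band matrices of fixed width in any dimension, percolation
clusters, and undirected sparse random graphs (condition on the graph). It also
covers Cayley digraphs of finite quotients converging to any residually finite
group. For an explicit case, take Cayley digraphs on $k\ge2$ generators that
converge to that of the free group, with uniform phases as weights and $v=0$.
The phases can be removed on the limiting tree. Hence the ESD converges to the
density
\[
 \frac{k^2(k-1)}{\pi(k^2-|z|^2)^2},\qquad |z|\le\sqrt k,
\]
computed in \cite{HL}.
\end{remark}

\subsection{Matrices with independent rows}
The estimates behind Theorem~\ref{thm:graphs} need neither sparsity nor a norm
bound. They hold under the following hypothesis.

\begin{assumption}[Anti-concentrated rows]\label{ass:rows}
The rows $M_1,\dots,M_N$ of $M$ are independent and square integrable. Put
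$\rho_i(x):=(\E|M_ix|^2)^{1/2}$ for $x\in\C^N$. There are $\sigma>0$,
$\alpha\in(0,1]$ and $K_1<\infty$ such that, for all $i$, $x$ and $r>0$,
\begin{enumerate}[label=\textnormal{(R\arabic*)}]
\item $\rho_i(x)\ge\sigma|x_i|$;
\item $\Pp\{|M_ix|<r\rho_i(x)\}\le K_1r^\alpha$.
\end{enumerate}
\end{assumption}

Unless stated otherwise, the positive constants $c,C,\lambda_0$ depend only on
$\alpha$ and $K_1$.

\begin{proposition}[Independent entries]\label{prop:entries}
Let $X_{ij}=A_{ij}+\sigma_{ij}\xi_{ij}$, with $A_{ij}\in\C$ and
$\sigma_{ij}\ge0$ deterministic. Suppose that the $\xi_{ij}$ are independent
and centered, have variance one, and satisfy \eqref{eq:regular} with common
constants. Then $X-z$ satisfies \textnormal{(R2)}, with constants depending only
on $\alpha_0$ and $K_0$. It satisfies \textnormal{(R1)} in each of the following
cases.
\begin{enumerate}[label=\textnormal{(\roman*)}]
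\item If $\min_i\sigma_{ii}>0$, one may take $\sigma=\min_i\sigma_{ii}$.
\item If $z\ne0$ and $\sum_j|A_{ij}|^2/\sigma_{ij}^2\le\kappa$ for all $i$,
 where $0/0=0$, one may take $\sigma=|z|/\sqrt{1+\kappa}$.
\end{enumerate}
\end{proposition}

In particular, centered entries with \emph{any} variance profile are covered,
with $\sigma=|z|$.

\begin{definition}
A random matrix $M$ is \emph{reciprocal} if $M^\T$ has the same law as $M$. It
is \emph{homogeneous} if its law is invariant under a transitive group of
permutations of $[N]$, acting simultaneously on rows and columns. It is
\emph{balanced} if it is reciprocal or homogeneous.
\end{definition}

Both properties are preserved when a scalar $z$ is subtracted.

\begin{theorem}[Dyson's bound]\label{thm:dyson}
Let $M$ be balanced and satisfy Assumption~\ref{ass:rows}. For
$\lambda\ge\lambda_0$ and $\eta=\sigma e^{-\lambda}$,
\begin{equation}\label{eq:dyson}
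 \E\bigl[L_\eta(M)-L_0(M)\bigr]\le C\frac{\log\lambda}{\lambda},
 \qquad
 \E\,\nu_M([0,\eta])\le C\frac{\log\lambda}{\lambda^2}.
\end{equation}
Moreover,
\begin{equation}\label{eq:lsv}
 \Pp\{s_N(M)\le\sigma e^{-t}\}\le2N^2e^{-ct^2/N}\qquad(0\le t\le N).
\end{equation}
If $M^\T=M$ almost surely, both right-hand sides in \eqref{eq:dyson} can be
replaced by $C(\eta/\sigma)^c$.
\end{theorem}

The last assertion is a polynomial Wegner estimate for the singular values of
an arbitrary complex symmetric matrix plus a random diagonal. For balanced
matrices in general, the exponents in \eqref{eq:dyson} and \eqref{eq:lsv}
cannot be improved.

\begin{proposition}[Dyson's chain]\label{prop:sharp}
Let $X_{i,i+1}=\xi_i$ for $i\in\mathbb Z/N\mathbb Z$, with iid standard complex
Gaussians $\xi_i$ and all other entries zero. Let $\log|z|=\E\log|\xi_1|$. There
are absolute constants $c,\lambda_1>0$ such that, for
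$\lambda_1\le\lambda\le\sqrt{N/3}$,
\[
 \E\,\nu_{X-z}([0,e^{-\lambda}])\ge c\lambda^{-2},\qquad
 \Pp\{s_N(X-z)\le e^{-\lambda}\}\ge c.
\]
\end{proposition}

\subsection{Matrices without symmetry}

\begin{theorem}[Variational formula]\label{thm:variational}
Let $M$ satisfy Assumption~\ref{ass:rows}. For $\lambda\ge\lambda_0$ and
$\eta=\sigma e^{-\lambda}$,
\[
 0\le\inf_{h\in\R^N}\E L_\eta(M^h)-\E L_0(M)\le C\frac{\log\lambda}{\lambda}.
\]
The function being minimized is convex in $h$. In addition,
$\Var L_0(M)\le C/N$.
\end{theorem}

The infimum runs over deterministic vectors and lies outside the expectation.

\begin{theorem}[Eigenvalue distributions]\label{thm:esd}
Let $X_N$ be random matrices with $\sup_NN^{-1}\E\|X_N\|_{\HS}^2<\infty$.
Suppose that, for each $z\ne0$, the matrices $X_N-z$ satisfy
Assumption~\ref{ass:rows} with parameters independent of $N$.
\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=2.2em]
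\item Let $\eta_N\downarrow0$ be any positive sequence and set
 $U_N(z):=\inf_h\E L_{\eta_N}(X_N^h-z)$. For every $\varphi\in C_c^\infty(\C)$,
 \[
  \E\left|\int\varphi\,d\mu_{X_N}
  -\frac1{2\pi}\int U_N\,\Delta\varphi\,d^2z\right|\longrightarrow0.
 \]
\item Suppose also that each $X_N$ is balanced and that
 $\E\nu_{X_N-z}\Rightarrow\nu_z$ for every $z\ne0$. Then
 $U(z):=\int\log s\,d\nu_z(s)$ is finite for $z\ne0$. Moreover
 $L_0(X_N-z)\to U(z)$ for every such $z$, and
 $\mu_{X_N}\Rightarrow(2\pi)^{-1}\Delta U$, both in probability.
\end{enumerate}
\end{theorem}

In (i), $\eta_N$ may decay arbitrarily slowly. Thus no information about
singular values on a prescribed $N$-dependent scale is required.

\begin{remark}[Growing bandwidth]
The bounded-density models of \cite{HanBand} are homogeneous. Their mean
singular value distributions converge to those of the shifted Ginibre
ensemble, by truncation and the moment method. Part (ii) therefore gives their
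circular law under a second moment. In view of \cite{HanSong}, we claim no
novelty for this special case.
\end{remark}

\subsection{Regularization by a diagonal perturbation}

\begin{theorem}\label{thm:diagonal}
Let $A_N$ be deterministic matrices of uniformly bounded norm that converge in
$*$-moments to an element $a$ of a tracial von Neumann algebra. Suppose that
each $A_N$ is complex symmetric or commutes with a transitive group of
permutation matrices. Let $D_N$ be diagonal with iid standard complex Gaussian
entries. There is a positive sequence $\sigma_N^*\to0$ such that, whenever
$\sigma_N\ge\sigma_N^*$ and $\sigma_N\to0$, the ESD of $A_N+\sigma_ND_N$
converges in probability to the Brown measure of $a$.
\end{theorem}

The Jordan block, which stays triangular under a diagonal perturbation, shows
that the symmetry hypothesis cannot be dropped.

\begin{remark}[What is not proved]
Condition (R2) excludes discrete entry laws, and we do not know whether
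Theorem~\ref{thm:graphs} holds for them. We do not know whether the factor
$\log\lambda$ in \eqref{eq:dyson} is necessary. For the band profiles of
\cite{HanBand}, a polynomial lower bound on $s_N$ is expected. The universal
bound \eqref{eq:lsv} does not give it.
\end{remark}

\section{Row estimates for minors}\label{sec:rows}

This section has two outputs: a moment bound for principal minors, and a
concentration bound for every minor. Through Section~\ref{sec:gauge} we divide
$M$ by $\sigma$, so that Assumption~\ref{ass:rows} holds with $\sigma=1$.

For $I,J\subset[N]$ with $|I|=|J|$, let $d(I,J)$ be the determinant of $M$ with
the rows in $I$ and the columns in $J$ deleted. An empty determinant equals
$1$. When $M$ is invertible, put
\[
 m(I,J):=\frac{|d(I,J)|^2}{|\det M|^2}.
\]

Set $\theta:=\alpha/2$ and $K:=K_1+2$. If $\rho_i(x)>0$, then Jensen's
inequality gives $\E(|M_ix|/\rho_i(x))^\theta\le1$. Integrating (R2) gives
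$\E(\rho_i(x)/|M_ix|)^\theta\le1+K_1$. Hence
\begin{equation}\label{eq:onerow}
 \E\exp\left(\theta\left|\log\frac{|M_ix|}{\rho_i(x)}\right|\right)\le K
 \qquad\text{whenever }\rho_i(x)>0.
\end{equation}

\begin{lemma}[Principal minors]\label{lem:principal}
All principal minors of $M$ are nonzero almost surely, and
\[
 \E\,m(I,I)^{\theta/2}\le K^{|I|}\qquad(I\subset[N]).
\]
\end{lemma}

\begin{proof}
Let $i\notin S$ and $S'=S\cup\{i\}$. Expansion along row $i$ gives
$d(S,S)=M_ix$. Here $x$ depends only on the rows outside $S'$, and
$x_i=d(S',S')$. By (R1), $\rho_i(x)\ge|d(S',S')|$. Downward induction on $|S|$,
using \eqref{eq:onerow}, shows that $d(S,S)\ne0$ almost surely and that
\begin{equation}\label{eq:pivot}
 \E\left[\left|\frac{d(S',S')}{d(S,S)}\right|^\theta\,\middle|\,
 M_j,\ j\ne i\right]\le K.
\end{equation}
Write $I=\{i_1,\dots,i_k\}$ and $S_l=\{i_1,\dots,i_l\}$. Then
\[
 m(I,I)^{\theta/2}=\prod_{l=1}^k
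 \left|\frac{d(S_l,S_l)}{d(S_{l-1},S_{l-1})}\right|^\theta .
\]
The factors after the $l$th do not involve row $i_l$. Integrate out the rows
$i_1,i_2,\dots,i_k$ in this order, and apply \eqref{eq:pivot} each time.
\end{proof}

Let $\mathcal A$ be the set of pairs $(I,J)$ with $|I|=|J|$ for which $d(I,J)$
is not almost surely zero.

\begin{lemma}[Concentration of minors]\label{lem:concentration}
For $(I,J)\in\mathcal A$, the variable $F:=\log|d(I,J)|$ is integrable,
$\Var F\le CN$, and
\begin{equation}\label{eq:subgaussian}
 \E e^{\beta(F-\E F)}\le e^{C\beta^2N}\qquad(|\beta|\le\theta/2).
\end{equation}
Consequently $a(I,J):=\E\log m(I,J)$ is finite, and
\begin{equation}\label{eq:moment}
 \E\,m(I,J)^\beta\le\exp\bigl(\beta a(I,J)+C\beta^2N\bigr)
 \qquad(0\le\beta\le\theta/8).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal F_j$ be generated by the first $j$ rows, and put
$Z_j:=\E[|d(I,J)|^2\mid\mathcal F_j]$. By multilinearity and independence,
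$0<Z_0<\infty$. If $j\in I$, then $Z_j=Z_{j-1}$. Otherwise, given
$\mathcal F_{j-1}$, the variable $Z_j$ is a nonnegative Hermitian form in
$M_j$. We can therefore write
\[
 Z_j=\sum_l|M_jx_l|^2,\qquad Z_{j-1}=\sum_l\rho_j(x_l)^2 .
\]
On $\{Z_{j-1}>0\}$, the ratio $Z_j/Z_{j-1}$ is a convex combination of the
variables $|M_jx_l|^2/\rho_j(x_l)^2$ with $\rho_j(x_l)>0$. Convexity of
$t^{-\theta/2}$ and \eqref{eq:onerow} give
$\E[(Z_{j-1}/Z_j)^{\theta/2}\mid\mathcal F_{j-1}]\le K$. By induction,
$\E|d(I,J)|^{-\theta}<\infty$. Thus $F$ is almost surely finite and integrable.

Let $\E_j$ integrate over row $j$ alone. For $j\notin I$ we have
$F=\log|M_jx|$, where $x$ depends on the other rows. Since $F$ is finite,
$\rho_j(x)>0$ almost surely. By \eqref{eq:onerow} and Jensen's inequality,
$|\E_jF-\log\rho_j(x)|\le\theta^{-1}\log K$. Hence
$\E_j\exp(\theta|F-\E_jF|)\le K^2$. This also holds trivially for $j\in I$.

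By independence, the martingale differences of $F$ are
$Y_j=\E[F-\E_jF\mid\mathcal F_j]$. Jensen's inequality gives
$\E[e^{\theta|Y_j|}\mid\mathcal F_{j-1}]\le K^2$. Since $Y_j$ is conditionally
centered,
\[
 \E[Y_j^2\mid\mathcal F_{j-1}]\le C,\qquad
 \E[e^{\beta Y_j}\mid\mathcal F_{j-1}]\le1+C\beta^2\quad(|\beta|\le\theta/2).
\]
This proves the variance bound and \eqref{eq:subgaussian}. For
\eqref{eq:moment}, apply \eqref{eq:subgaussian} to the pairs $(I,J)$ and
$(\varnothing,\varnothing)$, and use Cauchy--Schwarz.
\end{proof}

\part{The hard edge}

\section{A capacity inequality for balanced families of minors}

This section is deterministic. Its output, Proposition~\ref{prop:capacity},
bounds suitable averages of arbitrary minors by principal ones.

A probability measure $\pi$ on pairs $(I,J)$ with $|I|=|J|$ is called
\emph{balanced} if
\[
 p_i:=\pi\{i\in I\}=\pi\{i\in J\}\qquad\text{for every }i\in[N].
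\]

\begin{proposition}\label{prop:capacity}
Let $M$ be invertible and $\lambda>0$, and define
\begin{equation}\label{eq:R}
 R_\lambda(M):=\log\sum_{I\subset[N]}e^{-\lambda|I|/2}m(I,I)+Ne^{-\lambda/2}.
\end{equation}
For every balanced $\pi$,
\[
 \sum_{I,J}\pi(I,J)\bigl(\log m(I,J)-\lambda|I|\bigr)\le R_\lambda(M).
\]
\end{proposition}

Call a polynomial \emph{stable} if it does not vanish when all its variables
lie in the open upper half-plane. Identifying two variables preserves
stability. By the Gauss--Lucas and Hurwitz theorems, differentiating in a
variable or setting it equal to a real number gives a stable polynomial or
zero. Write $H(p):=-p\log p-(1-p)\log(1-p)$.

\begin{lemma}[Two variables]\label{lem:two}
If $Q(x,y)=q_0+q_1x+q_2y+q_3xy$ is stable with nonnegative coefficients, then
for $p\in[0,1]$,
\[
 \inf_{x,y>0}\frac{Q(x,y)}{x^py^{1-p}}\le e^{H(p)}(q_1+q_2).
\]
\end{lemma}

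\begin{proof}
We first claim that $q_0q_3\le q_1q_2$. Otherwise, for $\Im x>0$, the zero
$y=-(q_0+q_1x)/(q_2+q_3x)$ has imaginary part
$(q_0q_3-q_1q_2)\Im x/|q_2+q_3x|^2>0$, contradicting stability.

If $p=0$, let $x\to0$ and then $y\to\infty$. The case $p=1$ is symmetric. Let
$0<p<1$. We may increase $q_1,q_2$ and then $q_0$ by arbitrarily small amounts
while keeping $q_0q_3\le q_1q_2$, so assume $q_0,q_1,q_2>0$. Then
$Q\le(q_0+q_1x)(q_0+q_2y)/q_0$. Choose $q_1x=q_0p/(1-p)$ and
$q_2y=q_0(1-p)/p$. This gives
\[
 \frac{Q(x,y)}{x^py^{1-p}}\le e^{2H(p)}q_1^pq_2^{1-p}
 =e^{H(p)}\Bigl(\frac{q_1}p\Bigr)^p\Bigl(\frac{q_2}{1-p}\Bigr)^{1-p}
 \le e^{H(p)}(q_1+q_2),
\]
by the weighted arithmetic--geometric mean inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:capacity}]
We may assume that $m(I,J)>0$ on the support of $\pi$. Put $w=e^{-\lambda/2}$.
By the Cauchy--Binet formula,
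\begin{equation}\label{eq:P}
 P_0(x,y):=\frac{\det\bigl(w\diag(x)+M\diag(y)M^*\bigr)}{|\det M|^2}
 =\sum_{|I|=|J|}w^{|I|}m(I,J)\prod_{i\in I}x_i\prod_{j\notin J}y_j.
\end{equation}
If all variables lie in the upper half-plane, the matrix in the numerator has
positive definite imaginary part. So $P_0$ is stable. Define successively
\[
 P_i:=(\partial_{x_i}+\partial_{y_i})P_{i-1}\big|_{x_i=y_i=0},\qquad
 \Capa_i:=\inf_{x,y>0}\frac{P_i(x,y)}{\prod_{j>i}x_j^{p_j}y_j^{1-p_j}}.
\]
The $i$th operation sets $x_i=y_i=u$, differentiates in $u$, and sets $u=0$.
Thus each $P_i$ is stable or zero, is affine in each variable, and has
nonnegative coefficients. The $i$th operation retains the monomials containing
exactly one of $x_i,y_i$. After all $N$ steps only the terms with $I=J$ remain:
\[
 \Capa_N=P_N=\sum_Iw^{|I|}m(I,I)>0.
\]
In particular no $P_i$ is zero.

Fix positive values of $x_j,y_j$ for $j>i$, and apply Lemma~\ref{lem:two} to
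$P_{i-1}$ as a polynomial in $(x_i,y_i)$. Taking the infimum over the fixed
values gives $\Capa_{i-1}\le e^{H(p_i)}\Capa_i$.

To bound $\Capa_0$ from below, note that at positive $x,y$ the polynomial $P_0$
dominates each term of \eqref{eq:P}. Take logarithms and average over $\pi$.
Since $\pi$ is balanced, the variables contribute
$\sum_i(p_i\log x_i+(1-p_i)\log y_i)$. Therefore
\[
 \sum_{I,J}\pi(I,J)\Bigl(\log m(I,J)-\frac\lambda2|I|\Bigr)
 \le\log\Capa_0\le\log\sum_Iw^{|I|}m(I,I)+\sum_iH(p_i).
\]
Finally,
$H(p)\le\lambda p/2+\log(1+e^{-\lambda/2})\le\lambda p/2+e^{-\lambda/2}$, and
$\sum_ip_i=\sum_{I,J}\pi(I,J)|I|$. This proves the proposition.
\end{proof}

\section{Choice of the similarity and the hard-edge theorems}\label{sec:gauge}

We now take expectations in Proposition~\ref{prop:capacity} and dualize. We
then sum over all minors to prove Theorems~\ref{thm:dyson}
and~\ref{thm:variational}.

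\subsection{One similarity for all minors}
Write $h(I):=\sum_{i\in I}h_i$. Replacing $M$ by $M^h$ multiplies $m(I,J)$ by
$\exp(2h(J)-2h(I))$.

\begin{proposition}\label{prop:gauge}
For each $\lambda>0$ there is a deterministic $h\in\R^N$ such that
\begin{equation}\label{eq:gauge}
 a(I,J)+2h(J)-2h(I)\le\lambda|I|+CNe^{-c\lambda}
 \qquad\text{for all }(I,J)\in\mathcal A.
\end{equation}
If $M$ is balanced, then \eqref{eq:gauge} holds with $h=0$.
\end{proposition}

\begin{proof}
Put $\gamma=\theta/2\le1$. By subadditivity of $t^\gamma$, Jensen's inequality
and Lemma~\ref{lem:principal},
\[
 \E\log\sum_Ie^{-\lambda|I|/2}m(I,I)
 \le\frac1\gamma\log\sum_I\bigl(Ke^{-\gamma\lambda/2}\bigr)^{|I|}
 \le\frac{NK}\gamma e^{-\gamma\lambda/2}.
\]
Hence
\begin{equation}\label{eq:ER}
 \E R_\lambda(M)\le CNe^{-c\lambda}.
\end{equation}
Let $b(I,J):=\lambda|I|+CNe^{-c\lambda}-a(I,J)$, with the constants of
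\eqref{eq:ER}. We must solve the finite linear system
\[
 2\langle h,\mathbf 1_J-\mathbf 1_I\rangle\le b(I,J),\qquad(I,J)\in\mathcal A.
\]
By Farkas' lemma, it is solvable if $\sum\pi(I,J)b(I,J)\ge0$ for every
probability measure $\pi$ on $\mathcal A$ with
$\sum\pi(I,J)(\mathbf 1_J-\mathbf 1_I)=0$. These are exactly the balanced
measures on $\mathcal A$. The required inequality follows by taking
expectations in Proposition~\ref{prop:capacity} and using \eqref{eq:ER}.

The set of solutions is convex and invariant under adding constants to $h$. If
$M$ is reciprocal, then $\mathcal A$ and $b$ are symmetric in $(I,J)$. So $-h$
is a solution together with $h$, and hence so is $0$. If $M$ is homogeneous,
the solution set is invariant under the transitive group. Averaging a solution
over that group gives a constant vector, and again $0$ is a solution.
\end{proof}

\subsection{Summation over minors}
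By \eqref{eq:P} with $w=\eta^2$ and $x=y=(1,\dots,1)$,
\begin{equation}\label{eq:expansion}
 \mathcal D_h(\eta):=e^{2N(L_\eta(M^h)-L_0(M))}
 =\sum_{|I|=|J|}\eta^{2|I|}m(I,J)e^{2h(J)-2h(I)}.
\end{equation}
We also use the elementary bound
\begin{equation}\label{eq:binomial}
 \sum_{k=0}^N\binom Nk^2u^{k}\le(1+\sqrt u)^{2N}\le e^{2N\sqrt u}
 \qquad(u\ge0).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:variational}]
The lower bound holds because $L_\eta(M^h)\ge L_0(M^h)=L_0(M)$. Convexity
follows from \eqref{eq:expansion}, since the logarithm of a sum of exponentials
of affine functions is convex. The variance bound is
Lemma~\ref{lem:concentration} for $I=J=\varnothing$.

Let $\eta=e^{-\lambda}$, take $h$ from Proposition~\ref{prop:gauge}, and set
\[
 \beta:=\frac{4\log\lambda}{\lambda}.
\]
For $\lambda\ge\lambda_0$ we have $\beta\le\theta/8$, $e^{-c\lambda}\le\beta$
and $\lambda^{-2}\le\beta^2$. Raise \eqref{eq:expansion} to the power $\beta$
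and use subadditivity. By \eqref{eq:moment}, \eqref{eq:gauge} and
\eqref{eq:binomial},
\begin{align*}
 \E\,\mathcal D_h(\eta)^\beta
 &\le\exp\bigl(C\beta^2N+C\beta Ne^{-c\lambda}\bigr)
 \sum_{k=0}^N\binom Nk^2e^{-\beta\lambda k}\\
 &\le\exp\bigl(C\beta^2N+2N\lambda^{-2}\bigr)\le e^{C\beta^2N}.
\end{align*}
Jensen's inequality gives
\begin{equation}\label{eq:logD}
 \E\log\mathcal D_h(\eta)\le CN\frac{\log\lambda}\lambda,
\end{equation}
which is the upper bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dyson}]
Since $M$ is balanced, \eqref{eq:logD} holds with $h=0$. This is the first
estimate in \eqref{eq:dyson}. For the second, observe that
\[
 \log\mathcal D_0(\sqrt\eta)=\sum_j\log\Bigl(1+\frac\eta{s_j^2}\Bigr)
 \ge\lambda N\,\nu_M([0,\eta]).
\]
Apply \eqref{eq:logD} with $\lambda/2$ in place of $\lambda$, after doubling
$\lambda_0$.

For \eqref{eq:lsv}, use Proposition~\ref{prop:gauge} with $\lambda$ a large
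multiple of $\log(eN)$. It gives $a(\{i\},\{j\})\le C\log(eN)$ for all such
pairs in $\mathcal A$. By Cramer's rule,
\[
 s_N^{-2}\le\|M^{-1}\|_{\HS}^2=\sum_{i,j}m(\{i\},\{j\}).
\]
So if $s_N\le e^{-t}$, one of these terms is at least $e^{2t}/N^2$. For
$t\ge C_1\log(eN)$ with $C_1$ large, Markov's inequality and \eqref{eq:moment}
bound the probability by $N^2\exp(-\beta t+C\beta^2N)$. Take $\beta=c_1t/N$
with $c_1$ small. For $t<C_1\log(eN)$, the right-hand side of \eqref{eq:lsv} is
at least $1$ once $c$ is small enough.

Finally suppose that $M^\T=M$, so that $m(I,J)=m(J,I)$. The measure
$\frac12(\delta_{(I,J)}+\delta_{(J,I)})$ is balanced.
Proposition~\ref{prop:capacity} therefore gives, for every realization,
$m(I,J)\le\exp(\lambda|I|+R_\lambda(M))$. By \eqref{eq:expansion} and
\eqref{eq:binomial},
\[
 \log\mathcal D_0(e^{-\lambda})\le R_\lambda(M)+2Ne^{-\lambda/2}.
\]
Now use \eqref{eq:ER} and the inequality
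$N\nu_M([0,\eta])\log2\le\log\mathcal D_0(\eta)$.
\end{proof}

\part{Eigenvalue distributions}

\section{Convergence of the logarithmic potential}

This section proves Theorems~\ref{thm:esd}, \ref{thm:graphs}
and~\ref{thm:diagonal}. Throughout, $u_N(z):=L_0(X_N-z)$.

\subsection{From mean potentials to eigenvalues}
We use the following standard form of Girko's reduction.

\begin{lemma}\label{lem:girko}
Suppose that $\sup_NN^{-1}\E\|X_N\|_{\HS}^2<\infty$, and that
$\Var u_N(z)\to0$ for almost every $z$. Then, on every compact $B\subset\C$,
the functions $\E u_N$ are uniformly integrable and
\[
 \E\int_B|u_N-\E u_N|\,d^2z\longrightarrow0.
\]
If also $\E u_N\to U$ almost everywhere, then
$\mu_{X_N}\Rightarrow(2\pi)^{-1}\Delta U$ in probability.
\end{lemma}

\begin{proof}
Schur's inequality gives $\int|w|^2d\mu_{X_N}(w)\le N^{-1}\|X_N\|_{\HS}^2$.
Since $u_N(z)=\int\log|z-w|\,d\mu_{X_N}(w)$, Jensen's inequality yields
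\[
 \E\int_Bu_N^2\,d^2z\le C_B\,\E\int(1+|w|^2)\,d\mu_{X_N}(w)\le C_B'.
\]
Thus $u_N$ and $\E u_N$ are uniformly integrable for $\Pp\otimes d^2z$ on $B$,
and convergence in measure implies convergence in $L^1$. This proves the first
assertions. It also shows that $\E u_N\to U$ in $L^1(B)$ under the last
hypothesis. For $\varphi\in C_c^\infty(\C)$,
\begin{equation}\label{eq:girko}
 \int\varphi\,d\mu_{X_N}=\frac1{2\pi}\int u_N\,\Delta\varphi\,d^2z.
\end{equation}
This gives vague convergence in probability. The second moment bound upgrades
it to weak convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:esd}]
By Theorem~\ref{thm:variational}, $\Var u_N(z)\to0$ for every $z\ne0$, so
Lemma~\ref{lem:girko} applies.

(i) The same theorem gives $U_N(z)-\E u_N(z)\to0$ for every $z\ne0$. Taking
$h=0$ and using Jensen's inequality,
\[
 \E u_N(z)\le U_N(z)\le\frac12\log\bigl(N^{-1}\E\|X_N-z\|_{\HS}^2+\eta_N^2\bigr).
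\]
Hence $U_N$ is locally uniformly integrable, and $U_N-\E u_N\to0$ in
$L^1_{\rm loc}$. The claim follows from Lemma~\ref{lem:girko} and
\eqref{eq:girko}.

(ii) Fix $z\ne0$. For fixed $\eta>0$, weak convergence and the second moment
bound give
\[
 \E L_\eta(X_N-z)\longrightarrow
 U^{(\eta)}(z):=\frac12\int\log(s^2+\eta^2)\,d\nu_z(s).
\]
By Theorem~\ref{thm:dyson}, there is a function $\varepsilon_z(\eta)$, tending
to zero with $\eta$, such that
\[
 U^{(\eta)}(z)-\varepsilon_z(\eta)\le\liminf_N\E u_N(z)
 \le\limsup_N\E u_N(z)\le\inf_{\eta'>0}U^{(\eta')}(z)=U(z).
\]
Thus $U(z)$ is finite. Letting $\eta\downarrow0$ gives $\E u_N(z)\to U(z)$. The
variance bound and Lemma~\ref{lem:girko} complete the proof.
\end{proof}

\subsection{Graph limits}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
We check the hypotheses of Theorem~\ref{thm:esd}(ii). The average degree is
bounded, so $\E\|X_N\|_{\HS}^2=O(N)$. The matrix $X_N$ is reciprocal if $G_N$
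is undirected, and homogeneous if $G_N$ is vertex-transitive.

Proposition~\ref{prop:entries} gives (R2). If the potentials are random, its
case (i) gives (R1). Otherwise the weights are random, and case (ii) applies
with $\kappa=d_{\max}|\E w|^2/\Var w$, where $d_{\max}$ bounds the degrees. For
centered weights it applies with $\kappa=0$, without a degree bound.

It remains to show that $\E\nu_{X_N-z}$ converges to the distribution of
$|X_\infty-z|$ under $\tau$. Suppose first that the weights, potentials and
degrees are all bounded. Each moment of $(X_N-z)^*(X_N-z)$ under
$N^{-1}\E\operatorname{Tr}$ is the mean of a bounded function of a ball around a
uniform vertex. These moments converge, and the supports are uniformly bounded,
so the claim follows.

In general, replace by zero each weight or potential of modulus greater than
$R$, and each weight on an edge meeting a vertex of degree greater than $R$.
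This is a local operation. It changes $X_N$ and $X_\infty$ by operators whose
normalized $L^2$ norms tend to zero as $R\to\infty$, uniformly in $N$. The
quadratic Wasserstein distance between the singular value distributions of two
operators is at most the $L^2$ norm of their difference. This is Mirsky's
inequality; for general traces it follows from the trace inequality for
singular numbers in \cite{FK}. Let $N\to\infty$ and then $R\to\infty$.
\end{proof}

\subsection{Diagonal perturbations}

\begin{proof}[Proof of Theorem~\ref{thm:diagonal}]
Let $U^{(\eta)}(z):=\frac12\tau\bigl(\log(|a-z|^2+\eta^2)\bigr)$. As
$\eta\downarrow0$ it decreases to the logarithmic potential $U(z)$ of the Brown
measure, which is finite almost everywhere. Convergence in $*$-moments gives
$L_\eta(A_N-z)\to U^{(\eta)}(z)$, locally uniformly in
$(z,\eta)\in\C\times(0,\infty)$. Choose $\sigma_N^*\to0$ so slowly that the
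difference tends to zero uniformly for $|z|\le1/\sigma_N^*$ and
$(\sigma_N^*)^2\le\eta\le1$.

Put $X_N=A_N+\sigma_ND_N$. Then $X_N-z$ is balanced. By
Proposition~\ref{prop:entries}, it satisfies Assumption~\ref{ass:rows} with
$\sigma=\sigma_N$ and absolute constants $\alpha,K_1$. In particular
$\Var u_N(z)\le C/N$.

The function $\zeta\mapsto L_\eta(A_N-z+\zeta\sigma_ND_N)$ is subharmonic,
being a positive multiple of the logarithm of a sum of squared moduli of
polynomials. The law of $D_N$ is invariant under multiplication by a phase.
Averaging over $|\zeta|=1$ therefore gives
$\E L_\eta(X_N-z)\ge L_\eta(A_N-z)$. Apply Theorem~\ref{thm:dyson} with
$\eta=\sigma_N^2$, so that $\lambda=\log(1/\sigma_N)\to\infty$. We obtain
\[
 \E u_N(z)\ge L_{\sigma_N^2}(A_N-z)-o(1)\ge U(z)-o(1).
\]
In the other direction, fix $\eta>0$. By Mirsky's inequality,
\[
 \E u_N(z)\le\E L_\eta(X_N-z)\le L_\eta(A_N-z)+\frac{\sigma_N}\eta.
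\]
Hence $\limsup_N\E u_N(z)\le U^{(\eta)}(z)$. Let $\eta\downarrow0$ and apply
Lemma~\ref{lem:girko}.
\end{proof}

\appendix

\section{The row hypothesis for independent entries}\label{app:entries}

For a real random variable $Y$, put $Q(Y,t):=\sup_x\Pp\{x\le Y\le x+t\}$. The
Kolmogorov--Rogozin inequality \cite{Rogozin} states that, for independent real
$Y_j$ and $0<t_j\le t$,
\begin{equation}\label{eq:KR}
 Q\Bigl(\sum_jY_j,t\Bigr)\le
 Ct\Bigl(\sum_jt_j^2\bigl(1-Q(Y_j,t_j)\bigr)\Bigr)^{-1/2},
\end{equation}
with an absolute constant $C$.

\begin{proof}[Proof of Proposition~\ref{prop:entries}]
For $M=X-z$, write $M_ix=b_0+\sum_jb_j\xi_{ij}$, where
\[
 b_0=\sum_jA_{ij}x_j-zx_i,\qquad b_j=\sigma_{ij}x_j.
\]
Put $v^2:=\sum_{j\ge1}|b_j|^2$, so that $\rho_i(x)^2=|b_0|^2+v^2$. In case (i),
$v\ge\sigma_{ii}|x_i|$. In case (ii), Cauchy--Schwarz gives
\[
 |zx_i|\le|b_0|+\sqrt\kappa\,v\le\sqrt{1+\kappa}\,\rho_i(x).
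\]
This proves (R1).

For (R2), normalize $\rho_i(x)=1$. It suffices to treat $r\le1/16$. There are
three cases.

\emph{Small variance.} If $v\le r^{1/4}$, then $|b_0|\ge\sqrt3/2>r+1/2$.
Chebyshev's inequality bounds $\Pp\{|M_ix|<r\}$ by $4v^2\le4r^{1/2}$.

\emph{One large coefficient.} If $|b_j|\ge r^{1/2}$ for some $j\ge1$, condition
on the other variables. Then \eqref{eq:regular} gives the bound
$K_0r^{\alpha_0/2}$.

\emph{Many small coefficients.} Suppose that $v>r^{1/4}$ and $|b_j|<r^{1/2}$ for
all $j\ge1$. Choose $\varepsilon\in(0,1)$ with
$K_0\varepsilon^{\alpha_0}\le1/2$. If $b_j\ne0$, then $b_j\xi_{ij}$ lies in any
given square of side $\varepsilon|b_j|$ with probability at most $1/2$. So its
real part or its imaginary part, call it $Y_j$, satisfies
$Q(Y_j,\varepsilon|b_j|)\le3/4$. For one of these two choices, the
corresponding indices carry at least half of $v^2$. Apply \eqref{eq:KR} to that
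part of $M_ix$, with $t_j=\varepsilon|b_j|$ and $t=2r^{1/2}$. It gives
\[
 \Pp\{|M_ix|<r\}\le\frac{Cr^{1/2}}{\varepsilon v}\le\frac C\varepsilon r^{1/4}.
\]

Thus (R2) holds with $\alpha=\min\{\alpha_0/2,1/4\}$.
\end{proof}

\section{The lower bound for Dyson's chain}\label{app:dyson}

The following random walk argument is standard; sharp asymptotics for related
chains are in \cite{Dyson,KV}.

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Put $\ell=\lceil\lambda^2\rceil$. The cycle contains
$\lfloor N/(2\ell+2)\rfloor\ge cN/\lambda^2$ disjoint arcs of $2\ell+2$
vertices. Label one such arc $-1,0,\dots,2\ell$. Define a vector $x$ by
\[
 x_0=1,\qquad x_{j+1}=zx_j/\xi_j\quad(0\le j<2\ell),
\]
with all other coordinates zero. The only nonzero coordinates of $(X-z)x$ are
$\xi_{-1}$ at position $-1$ and $-zx_{2\ell}$ at position $2\ell$.

The process $\log|x_j|$ is a centered random walk with finite positive step
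variance. By the central limit theorem, for large $\lambda$ the event
\[
 \log|x_\ell|\ge2\lambda,\qquad\log|x_{2\ell}|\le0,\qquad|\xi_{-1}|\le1
\]
has probability at least $c$. Since $|z|<1$, on this event
\[
 \|(X-z)x\|\le\sqrt2\,e^{-2\lambda}\|x\|\le e^{-\lambda}\|x\|.
\]
This proves the second claim.

Vectors from different arcs have disjoint supports, and so do their images. By
the min--max principle, the number of singular values at most $e^{-\lambda}$ is
at least the number of arcs on which the event occurs. Taking expectations
proves the first claim.
\end{proof}

\end{document}
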